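\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}{Question}

\title[Symplectomorphic surfaces via degenerations]{Symplectomorphisms of Horikawa surfaces and of double covers via degenerations}
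\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that homeomorphic minimal surfaces of general type with $K^2\le 2p_g-3$ and $p_g\ge7$ are symplectomorphic for their canonical symplectic forms. In particular, the two deformation types on the line $K^2=2p_g-3$ are diffeomorphic. We also compare, in every fiber genus $g\ge2$, the double cover of $\FF_{2k}$ with disconnected branch curve and the double cover of $\PP^1\times\PP^1$ with the same invariants. For $k\ge g+1$ they are symplectomorphic exactly when their canonical classes have the same divisibility. In each case both surfaces degenerate to the same two components with different gluings. A Lagrangian disk coming from a toric corner is used to remove the difference.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Statement of the main result}
A minimal complex surface of general type satisfies Noether's inequality $K^2\ge 2p_g-4$. The surfaces with $K^2=2p_g-4$ and with $K^2=2p_g-3$ are the \emph{Horikawa surfaces} of the first and second kind. They are regular. Write $\FF_e$ for the Hirzebruch surface, $\Delta$ for a section of square $-e$, and $\Gamma$ for a fiber. We recall Horikawa's classification \cite{Ho1,Ho2} for $p_g\ge7$; a summary is in \cite[\S2.2]{ANY}. For each value of $(K^2,p_g)$ there is one deformation type, apart from the following cases, where $k\ge3$.
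\begin{itemize}
\item[(H1)] For $(K^2,p_g)=(8k-8,4k-2)$ there are two types. One consists of the surfaces with canonical image $\FF_{2k}$. The two types are homeomorphic if and only if $k$ is odd.
\item[(H2)] For $(K^2,p_g)=(8k-9,4k-3)$ there are two types. One consists of the surfaces with canonical image $\FF_{2k-1}$.
\end{itemize}

If $K$ is ample, all K\"ahler forms in the class $c_1(K)$ are isotopic by Moser's theorem. Catanese \cite[Theorem 1.3]{Ca} extends this \emph{canonical symplectic structure} to all minimal surfaces of general type and shows that, up to symplectomorphism, it depends only on the deformation type.

\begin{defn}
Two minimal surfaces of general type are \emph{canonically symplectomorphic} if their canonical symplectic structures are symplectomorphic.
\end{defn}

\begin{thm}\label{thmHorikawa}
Let $X$ and $X'$ be minimal surfaces of general type, each with $p_g\ge7$ and $K^2\le2p_g-3$. If $X$ and $X'$ are homeomorphic, they are canonically symplectomorphic. The two deformation types in \textup{(H2)} are canonically symplectomorphic for every $k\ge3$.
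\end{thm}

\subsection{Double covers of Hirzebruch surfaces}
The pairs in (H1) have analogues in every fiber genus. For $g\ge2$ and $k\ge3$ consider
\begin{itemize}
\item the double cover $X^c_{g,k}$ of $\PP^1\times\PP^1$ branched along a smooth curve of bidegree $(2g+2,2gk)$;
\item the double cover $X^d_{g,k}$ of $\FF_{2k}$ branched along the disjoint union of $\Delta$ and a smooth curve in $|(2g+1)(\Delta+2k\Gamma)|$.
\end{itemize}
Both have ample canonical class and a fibration by curves of genus $g$, and their Chern numbers agree. For $g=2$ they represent the two types in (H1).

\begin{thm}\label{thmDouble}
Let $g\ge2$ and $k\ge g+1$, and put $d=\gcd(g-1,k-2)$. The following are equivalent.
\begin{enumerate}
\item $X^c_{g,k}$ and $X^d_{g,k}$ are canonically symplectomorphic.
\item $X^c_{g,k}$ and $X^d_{g,k}$ are diffeomorphic.
\item Their canonical classes have the same divisibility.
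\item $(k-2)/d$ is odd.
\end{enumerate}
\end{thm}

\begin{rmk}
The two surfaces lie in different irreducible components of the moduli space. Indeed, let $S$ be the base of the cover and $2B$ the branch class. The anti-invariant part of $H^1(T_X)$ is dual to $H^1(\Omega^1_S(K_S+B))$, which is zero by Bott vanishing. So each of the two irreducible families is open in moduli. They are disjoint because $S$ is the canonical image.
\end{rmk}

\subsection{The general context}
Whether the homeomorphic pairs in (H1) are diffeomorphic is the Horikawa problem \cite[Problem 4.101]{Ki}. Auroux \cite{Au} showed that the first pair is related by a Luttinger surgery. Rana and Rollenske \cite{RR} found a common non-normal stable limit of the two types, and normal limits are studied in \cite{MNU,AEHK}.

Very recently, Akhmedov and Katzarkov \cite{AK} proved that all the homeomorphic pairs in (H1) are diffeomorphic. Akhmedov, Auroux and Katzarkov \cite{AAK} proved, using Luttinger surgery and Lagrangian disks, that the pair with $K^2=16$ is canonically symplectomorphic. They also state that their method extends to the higher pairs. These are the results closest to ours. We give an independent proof for all of (H1), but we claim no priority there. The new cases are the surfaces of the second kind in Theorem \ref{thmHorikawa} and the genera $g\ge3$ in Theorem \ref{thmDouble}. To our knowledge, even the existence of a diffeomorphism was open in those cases.

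Our method comes from the work of Chakravarthy and Groman \cite{CG} on K3 surfaces. They study a smooth fiber through a normal crossings degeneration with a taming form. After a local modification, parallel transport preserves a moment map, as in the work of Ruan \cite{Ru}. Almost toric geometry on the components can then be carried over to the smooth fiber. A surface of general type has no global almost toric fibration, but a small toric region in one component turns out to be enough.

We use several other known ideas. The symplectic sum is taken from \cite{Go1}, and the disk at a toric corner is one of Symington's visible Lagrangians \cite{Sy}. That a vanishing disk makes a regluing trivial is familiar in the smooth category \cite{Go2}. Lemma \ref{lmSubtract} is a variant of Humphries' argument \cite{Hu} for reducing the number of Dehn twist generators. In case (H1), our degenerations are semistable models for limits of the kind found in \cite{RR}.

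\subsection{Outline of the proof}
Each of the two surfaces degenerates to a union $Y\cup_CF$. Here $C$ is a hyperelliptic curve of genus $k-1$, the surface $F$ is ruled, and the pair $(Y,C)$ is the same for both. The comparison has two steps.
\begin{itemize}
\item In the \emph{preparatory step} (\S\ref{secPrep}) we show that the canonical symplectic structure is determined by the two components and the identification of the normal bundles of $C$. After deforming $F$, the two degenerations differ only by a twist of this identification by a class in $H^1(C;\Z)$. Only the reduction of this class modulo $2$ is prescribed.
\item In the \emph{main step} (\S\ref{secMain}) we realize a twist in every class modulo $2$ as the monodromy of a loop of symplectic pairs $(Y,C)$. The algebraic loops we use give only hyperelliptic mapping classes. A toric corner gives one more loop. A Euclidean algorithm on Dehn twists then produces the required twists.
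\end{itemize}
The degenerations are written down in \S\ref{secModels}, where both theorems are proved.

\subsection{Remaining cases}
The toric loop needs a circle that encloses $2g$ of the $2k$ branch points of $C\to\PP^1$, but not all of them. This is why Theorem \ref{thmDouble} assumes $k\ge g+1$. For each $g$, finitely many values of $k$ are left undecided.
\begin{ques}
Does Theorem \ref{thmDouble} hold for $3\le k\le g$?
\end{ques}

\section{The preparatory step}\label{secPrep}

\subsection{Gluing data}
A \emph{symplectic pair} $(Y,C,\om)$ is a closed symplectic $4$-manifold with a closed connected symplectic surface. Its normal bundle $N_{C/Y}$ is an oriented plane bundle. A \emph{deformation} of pairs is a smooth family over $[0,1]$ in which $[\om]$ is constant.

\begin{defn}
A \emph{gluing datum} $\cD=(Y,F,\psi)$ consists of two symplectic pairs $(Y,C_Y,\om_Y)$ and $(F,C_F,\om_F)$ whose surfaces have equal area, together with an isomorphism $\psi$ of their normal bundles. We require $\psi$ to reverse the orientation of the fibers and to cover an orientation preserving diffeomorphism. Two data are \emph{equivalent}, written $\cD\sim\cD'$, if they are isomorphic to the ends of a smooth family of data in which $[\om_Y]$ and $[\om_F]$ are constant.
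\end{defn}

We use $\psi$ to identify both surfaces with one surface $C$. A class $\xi\in H^1(C;\Z)=[C,S^1]$ defines, up to homotopy, a fiberwise rotation $r_\xi$ of $N_{C/Y}$. We write $\cD\cdot\xi=(Y,F,\psi\circ r_\xi)$.

\begin{defn}
A \emph{canonical degeneration} is a proper holomorphic map $\pi:\cX\to\bD$ from a K\"ahler threefold $(\cX,\Om)$ to a disk, such that
\begin{itemize}
\item $\pi^{-1}(0)$ is a reduced union $Y\cup F$ of two smooth surfaces meeting transversely in a connected curve $C$, whose self-intersection in $Y$ is nonzero;
\item $\pi$ is a submersion away from $C$, and for $\eps\ne0$ the restriction of $[\Om]$ to $X_\eps=\pi^{-1}(\eps)$ is $c_1(K_{X_\eps})$.
\end{itemize}
\end{defn}

The holomorphic line bundles $N_{C/Y}$ and $N_{C/F}$ are then dual, by a pairing which is unique up to a constant. Together with a Hermitian metric this gives a gluing datum $\cD(\cX)$, well defined up to equivalence.

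\begin{prop}\label{propData}
If $\cD(\cX)\sim\cD(\cX')$, then the smooth fibers of $\cX$ and $\cX'$ are symplectomorphic.
\end{prop}

\subsection{Parallel transport}
Suppose that $\om_Y$ and $\om_F$ restrict to the same form $\sigma$ on $C$. Let $N\to C$ be a Hermitian line bundle with unit circle bundle $M$ and connection form $\theta$. Identify the complement of the zero section in $N$ with $M\times(0,\infty)$, using the coordinate $m=|u|^2/2$. Identify the complement of the zero section in $N^{-1}$ with $M\times(-\infty,0)$, using $m=-|v|^2/2$ and matching unit vectors by $uv=1$.

A \emph{neck structure} is a choice of $(N,\theta)$ and of tubular neighborhoods of $C$ in $Y$ and $F$, modeled on $N$ and $N^{-1}$. In these neighborhoods both forms must equal $\sigma+d(m\theta)$, and $\psi$ must be the conjugate linear map $N\to N^{-1}$ given by the metric. The \emph{sum} is the symplectic manifold
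\[
(Y\setminus C)\ \cup\ \bigl(M\times(-m_0,m_0),\ \sigma+d(m\theta)\bigr)\ \cup\ (F\setminus C),
\]
where $m_0>0$ is small. The next lemma is a two-component version of the preparatory step of \cite{CG}.

\begin{lemma}\label{lmTransport}
The smooth fiber of a canonical degeneration $\cX$ is symplectomorphic to the sum of a datum equivalent to $\cD(\cX)$.
\end{lemma}
\begin{proof}
Let $N=\cO(F)|_C$. Choose a smooth retraction of a neighborhood of $C$ onto $C$ whose fibers are $\Om$-orthogonal to $C$. On this neighborhood, identify $\cO(F)$ smoothly with the pullback of $N$, and hence $\cO(Y)$ with the pullback of $N^{-1}$. The defining sections $u$ of $F$ and $v$ of $Y$ then identify a neighborhood of $C$ with a neighborhood of the zero section in $N\oplus N^{-1}$. The derivative of this identification is complex linear along $C$, and $\pi=uv$.

Put $\sigma=\Om|_C$. A Hermitian metric and connection on $N$ give angular forms $\theta_u,\theta_v$ and a closed form
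\[
\Om_0=\sigma+\tfrac12\,d\bigl(|u|^2\theta_u+|v|^2\theta_v\bigr),
\]
which tames the complex structure near $C$. The difference $\Om_0-\Om$ pulls back to zero on $C$. The radial homotopy formula gives $\Om_0-\Om=d\beta$ with $|\beta|=O(r)$, where $r^2=|u|^2+|v|^2$. Take a logarithmic cutoff $\chi(r)$ with small support, equal to $1$ near $0$, and with $\sup|r\chi'|$ small. Then
\[
\Om'=\Om+d(\chi\beta)=(1-\chi)\Om+\chi\Om_0+d\chi\wedge\beta
\]
tames the complex structure. So does every form on the segment from $\Om$ to $\Om'$. Replacing $\Om$ by $\Om'$ therefore changes neither the equivalence class of the datum nor, by Moser's theorem, the symplectomorphism type of $X_\eps$.

Let $\eps>0$ and $m_0$ be small, and put $m=(|u|^2-|v|^2)/2$. On $\pi^{-1}([0,\eps])\setminus C$ near $C$ we have coordinates
\[
(\pi,m,z)\in\bigl([0,\eps]\times(-m_0,m_0)\setminus\{(0,0)\}\bigr)\times M,
\]
where $z=u/|u|$ or $z=(v/|v|)^{-1}$, whichever is defined. Since $uv$ is real, $\theta_v=-\theta_u$ there, so $\Om'$ restricts to $\sigma+d(m\theta_u)$. Thus parallel transport along $[0,\eps]$ preserves $m$ and $z$. Outside this region the trajectories stay in a compact set on which $\pi$ is a submersion. Parallel transport is therefore a symplectomorphism
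\[
X_\eps\setminus\{m=0\}\longrightarrow (Y\setminus C)\sqcup(F\setminus C)
\]
which respects the coordinates $(m,z)$. This presents $X_\eps$ as a sum.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propData}]
By Lemma \ref{lmTransport} there is a family of data $\cD_s$, $s\in[0,1]$, with neck structures at both ends whose sums are the two fibers. Apply Moser's argument on $C$ and extend the resulting isotopies to $F$. We may then assume that every $\psi_s$ covers a symplectomorphism. After rescaling, $\psi_s$ is fiberwise anti-symplectic.

Metrics, connections, and tubular neighborhoods with a given derivative form contractible spaces. The Moser argument proving the symplectic neighborhood theorem works with parameters, and it changes nothing when the form is already standard. Hence the two neck structures extend over $[0,1]$; compare \cite[Theorem 1.4]{Go1}. Trivializing the family of sums, we get symplectic forms $\om_s$ on one manifold $X$. On a fixed neck $M\times(-m_0,m_0)$ they equal $\sigma_s+d(m\theta_s)$.

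The class $[\om_s]-[\om_0]$ vanishes on $Y\setminus C$ and on $F\setminus C$. By Mayer--Vietoris it comes from $H^1(M;\R)$. This group is $H^1(C;\R)$, because $M$ has nonzero Euler number. Fix a bump function $b(m)$ of integral $1$ supported in the neck. Then
\[
[\om_s]-[\om_0]=[\,b(m)\,dm\wedge\alpha_s\,]
\]
for closed $1$-forms $\alpha_s$ on $C$, which we choose to depend linearly on the left side. The first Chern class is constant along the path, so
\[
[\om_1]=-c_1(X,\om_1)=-c_1(X,\om_0)=[\om_0].
\]
Hence $\alpha_0=\alpha_1=0$.

Put $\om'_s=\om_s-b(m)\,dm\wedge\alpha_s$. The forms $\sigma_s$, $d\theta_s$ and $\alpha_s$ are pulled back from a surface, so $\om_s\wedge dm\wedge\alpha_s=0$ and $(\om'_s)^2=\om_s^2$. Thus $\om'_s$ is a path of cohomologous symplectic forms from $\om_0$ to $\om_1$, and Moser's theorem applies.
\end{proof}

\subsection{Deforming the ruled component}
Let $q:C\to\PP^1$ be a double cover with $2k$ branch points, where $k\ge3$. Put $H=q^*\cO(1)$, so that $K_C\cong H^{k-2}$. For $L\in\Pic^0(C)$ the bundle $q_*L$ has rank $2$ and degree $-k$. Let $F_L$ be its bundle of rank one quotients. The surjection $q^*q_*L\to L$ embeds $C$ in $F_L$ as a bisection. By adjunction,
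\begin{equation}\label{eqNormal}
N_{C/F_L}=K_C\otimes L^2\otimes q^*(\det q_*L\otimes K_{\PP^1})^{-1}\cong L^2\otimes H^{2k}.
\end{equation}
For $\eta>0$ the class $K_{F_L}+(1+\eta)C\equiv(k-2)\Gamma+\eta C$ is ample. This follows from Nakai's criterion, since $C^2=4k$ and $C\cdot\Gamma=2$. We give $F_L$ a K\"ahler form in this class.

Suppose that $C$ also lies in a K\"ahler surface $Y$, with the same area and with normal bundle $H^{-2k}$. If $L^2\cong\cO_C$, then \eqref{eqNormal} gives a gluing datum $\cD_L=(Y,F_L,\psi_L)$. Its equivalence class depends on the K\"ahler forms only through their classes. We identify the $2$-torsion subgroup of $\Pic^0(C)$ with $H^1(C;\Z/2)$.

\begin{lemma}\label{lmPicard}
Let $L,L'$ be $2$-torsion line bundles, and let $\xi\in H^1(C;\Z)$ reduce to $L'\otimes L^{-1}$ modulo $2$. Then $\cD_{L'}\sim\cD_L\cdot(\pm\xi)$ for some choice of sign.
\end{lemma}
\begin{proof}
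Represent $\xi$ by a closed real $1$-form. Let $P_s$ be the trivial smooth line bundle with holomorphic structure $\bar\partial+\pi i s\,\xi^{0,1}$, and put $L_s=L\otimes P_s$. Then $L_0=L$ and $L_1\cong L'$. The pairs $(F_{L_s},C)$ form a deformation, and the isomorphisms \eqref{eqNormal} can be chosen smoothly in $s$.

Glue $F_{L_s}$ to $Y$ using the smooth trivialization $1$ of $L_s^2\cong P_s^2$. At $s=0$ this gives $\cD_L$. At $s=1$ the holomorphic trivialization of $P_1^2$ is the function $\exp(-2\pi i\int\xi):C\to S^1$, so the gluing differs from $\psi_{L'}$ by $r_{\pm\xi}$. Twisting the whole family by the inverse rotation proves the claim.
\end{proof}

\subsection{Conclusion of the preparatory step}
A \emph{loop} at a pair $(Y,C,\om)$ is a deformation with both ends identified with that pair. Trivializing the family of normal bundles over $[0,1]$ gives its \emph{monodromy} $\Psi$. This is an isotopy class of automorphisms of $N_{C/Y}$ covering diffeomorphisms of $C$. The monodromies of all loops form a group $G$. Set
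\[
G_0=\{\xi\in H^1(C;\Z): r_\xi\in G\}.
\]
This subgroup is invariant under the action of $G$ on $H^1(C;\Z)$. We say that the pair \emph{absorbs twists} if $G_0\to H^1(C;\Z/2)$ is surjective. This property is invariant under deformation.

\begin{prop}\label{propSummary}
Let $\cX$ and $\cX'$ be canonical degenerations with data $\cD_L$ and $\cD_{L'}$, built from the same pair $(Y,C)$. If this pair absorbs twists, then their smooth fibers are symplectomorphic.
\end{prop}
\begin{proof}
Carrying $\psi$ along a loop with monodromy $\Psi$ shows that $(Y,F,\psi)\sim(Y,F,\psi\circ\Psi^{-1})$. So $\cD_L\cdot(\pm\xi)\sim\cD_L$ for every $\xi\in G_0$. Choose $\xi\in G_0$ reducing to $L'\otimes L^{-1}$, and apply Lemma \ref{lmPicard} and Proposition \ref{propData}.
\end{proof}

\section{The main step}\label{secMain}

From now on we fix integers $(g,k,\nu)$ of one of the following two kinds:
\begin{itemize}
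\item[(A)] $\nu=0$, $g\ge2$, $k\ge g+1$, and $(k-2)/d$ is odd, where $d=\gcd(g-1,k-2)$;
\item[(B)] $\nu=1$, $g=2$, $k\ge3$.
\end{itemize}
Case (B) will give the surfaces of the second kind. Put $n=(2g-1)k-2$.

\subsection{The common component}
Use coordinates $(t,x)$ on $\FF_{2k}$, where $t$ is the base coordinate and $\Delta=\{x=\infty\}$. Let $a,a_1,e$ be sections of the line bundles of degrees $2k$, $4k$ and $2k(2g+1)-6\nu$ on $\PP^1$, written as polynomials in $t$. Consider the double cover of $\FF_{2k}$ given by
\begin{equation}\label{eqY}
\overline Y:\qquad w^2=a\,x^{2g}+a_1x^{2g-1}+t^{6\nu}e .
\end{equation}
Let $\cU$ be the set of triples $(a,a_1,e)$ such that
\begin{itemize}
\item $a$ has $2k$ distinct roots in $\C$;
\item in case (A), $\overline Y$ is smooth;
\item in case (B), $a(0)a_1(0)e(0)\ne0$ and $\overline Y$ is smooth away from $t=x=0$.
\end{itemize}
The set $\cU$ is Zariski open, hence connected, and it is nonempty by Bertini's theorem. In case (B) the singular point has the form $w^2=x^3+t^6$. Its minimal resolution has one exceptional curve, which is elliptic of square $-1$.

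Let $Y$ be the minimal resolution of $\overline Y$, and let $C=\{w^2=a\}\subset Y$ be the preimage of $\Delta$. Then $q=t:C\to\PP^1$ has $2k$ branch points, and $N_{C/Y}=q^*\cO(-2k)$.

The substitution $x=t^{2\nu}x'$, $w=t^{3\nu}w'$ gives a double cover of $S'=\FF_{2k-2\nu}$,
\begin{equation}\label{eqYprime}
Y':\qquad w'^2=t^{2\nu}a\,x'^{2g}+a_1x'^{2g-1}+e .
\end{equation}
In case (A), $Y'=Y$. In case (B), $Y'$ agrees with $Y$ over $t\neq0$, and its fiber over $0$ is a smooth elliptic curve. The fiber of $Y$ over $0$ has two components. So $Y\to Y'$ is the blow-up of one point. This point is the node of the image $\{w'^2=t^2a\}$ of $C$, because $C$ is smooth. The exceptional curve $E$ therefore has $C\cdot E=2$. In both cases the pairs $(Y,C)$ form a smooth family over $\cU$.

Let $p:Y\to S'$ be the resulting morphism, and let $A=\frac12\Delta+(n-\nu)\Gamma$ on $S'$. This class is ample, since $A\cdot\Delta=n-k\ge2k-2$. For $0<\rho\le\frac14$ put $\eta=g-\frac32-\rho>0$. The canonical class of $Y'$ is the pullback of $(g-2)\Delta+(n-\nu)\Gamma$, and it follows that
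\begin{equation}\label{eqKappa}
\kappa_\rho:=K_Y+(1-\eta)C=p^*A+\rho\,C .
\end{equation}
We have $\kappa_\rho\cdot C=2(n-k)-4k\rho>0$. The class $\kappa_\rho$ is also positive on every other curve, because $p$ contracts no curve except $E$. Its square is positive, so it is ample at every point of $\cU$. Thus any two of the pairs $(Y,C)$, with K\"ahler forms in the class $\kappa_\rho$, are related by a deformation.

\begin{prop}\label{propAbsorb}
There is a rational $\rho\in(0,\frac14]$ such that the pairs $(Y,C)$, with K\"ahler forms in the class $\kappa_\rho$, absorb twists.
\end{prop}

\subsection{Proof of Proposition \ref{propAbsorb}}
Let $M$ be the circle bundle of $N_{C/Y}$. Its Euler number $-4k$ is even, so the class $\mu\in H_1(M;\Z/2)$ of a fiber is nonzero.

A \emph{lift} of a simple closed curve $c\subset C$ is a section $\hat c$ of $M$ over $c$. We consider curves with lifts up to isotopy. Trivialize $M$ over an annulus around $c$ so that $\hat c$ is constant. Let $\tau_{\hat c}=T_c\times\id$ there, where $T_c$ is the Dehn twist, and extend by the identity. We call $\hat c$ \emph{vanishing} if $\tau_{\hat c}\in G$. We need three elementary facts.
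\begin{itemize}
\item[(T1)] We have $\Psi\tau_{\hat c}\Psi^{-1}=\tau_{\Psi(\hat c)}$. So $G$ permutes the vanishing lifts.
\item[(T2)] If two lifts $\hat c,\hat c'$ of $c$ differ by $l$ turns around the fiber, then $\tau_{\hat c}\tau_{\hat c'}^{-1}=r_{\pm l\PD[c]}$. Indeed, the two trivializations differ by $e^{il\phi}$, where $\phi$ is the angle on the annulus, and $T_c$ increases $\phi$ by $2\pi$ across the annulus.
\item[(T3)] Let $c_1,\dots,c_l$ be a \emph{chain}: consecutive curves meet once transversely, and the others are disjoint. For any lifts, $\tau_{\hat c_1}\cdots\tau_{\hat c_l}$ takes $\hat c_i$ to $\hat c_{i+1}$ for $i<l$. Indeed, over a regular neighborhood of the chain there is a trivialization in which all the lifts are constant. The corresponding statement for the $T_{c_i}$ follows from the braid relations.
\end{itemize}

The normal coordinate $u=1/x$ trivializes $M$ over $\{t\ne\infty\}$. For a curve $c$ in this region, $c^\flat$ denotes the constant lift.

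Choose an embedded arc in $\C$ that passes through the roots $t_1,\dots,t_{2k}$ of $a$ in order. Let $\gamma_i\subset C$ be the preimage of the subarc from $t_i$ to $t_{i+1}$. The curves $\gamma_1,\dots,\gamma_{2k-1}$ form a chain. For $0\le j\le k-2$ choose nested circles $\ell_j\subset\C$ such that $\ell_j$ encloses exactly $t_1,\dots,t_{2j+2}$ and crosses the arc once.

The preimage of $\ell_j$ has two components, and we write $\delta_j$ for either of them. They are the boundary curves of a regular neighborhood of $\gamma_1\cup\dots\cup\gamma_{2j+1}$. Each of them bounds a planar surface in $\{t\ne\infty\}$ together with $\gamma_1,\gamma_3,\dots,\gamma_{2j+1}$. So every lift of $\delta_j$ satisfies
\begin{equation}\label{eqParity}
[\hat\delta_j]=[\gamma_1^\flat]+[\gamma_3^\flat]+\dots+[\gamma_{2j+1}^\flat]+\lambda\mu\quad\text{in }H_1(M;\Z/2),
\end{equation}
where $\lambda\in\Z/2$ counts the turns by which it differs from $\delta_j^\flat$. We call $\lambda$ the \emph{parity} of the lift.

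The following lemma contains the geometry. It is proved in \S\ref{secLoops}.

\begin{lemma}\label{lmLoops}
One can choose a point of $\cU$, a rational $\rho\in(0,\frac14]$, a K\"ahler form in the class $\kappa_\rho$, and an arc as above, so that
\begin{enumerate}
\item $\gamma_1^\flat,\dots,\gamma_{2k-1}^\flat$ are vanishing;
\item $G$ contains the natural lift to $q^*\cO(-2k)$ of the covering involution of $C$;
\item $\delta_{g-1-\nu}$ has a vanishing lift of parity $1$.
\end{enumerate}
\end{lemma}

Let $\Lambda$ be the set of pairs $(j,\lambda)$ such that $\delta_j$ has a vanishing lift of parity $\lambda$. By part (2), it does not matter which component $\delta_j$ is used.

\begin{lemma}\label{lmSubtract}
If $(i,\lambda),(j,\lambda')\in\Lambda$ and $0<i<j$, then $(j-i,\lambda+\lambda')\in\Lambda$.
\end{lemma}
\begin{proof}
Cut the annulus between $\ell_i$ and $\ell_j$ along the part of the arc from $\ell_i$ to $t_{2j+2}$. The result is an annulus over which $q$ is a trivial cover. Hence, for a suitable choice of components, $\delta_j$ is isotopic to a boundary curve of a regular neighborhood of the chain
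\[
\delta_i,\ \gamma_{2i+2},\ \gamma_{2i+3},\ \dots,\ \gamma_{2j+1}.
\]
Let $\hat\delta_i$ and $\hat\delta_j$ be vanishing lifts of parities $\lambda$ and $\lambda'$.

The chain can be prolonged by $\gamma_{2j+2}$. By (T3), an element of $G$ takes the lifted chain $(\hat\delta_i,\gamma^\flat_{2i+2},\dots,\gamma^\flat_{2j+1})$ to $(\gamma^\flat_{2i+2},\dots,\gamma^\flat_{2j+2})$. Now apply (T3) repeatedly to the chain of all the $\gamma$'s. We obtain $\Psi\in G$ taking the lifted chain to $(\gamma_1^\flat,\dots,\gamma^\flat_{2(j-i)+1})$. Then $\Psi(\hat\delta_j)$ is a vanishing lift of $\delta_{j-i}$.

By \eqref{eqParity},
\[
[\hat\delta_j]=[\hat\delta_i]+[\gamma^\flat_{2i+3}]+[\gamma^\flat_{2i+5}]+\dots+[\gamma^\flat_{2j+1}]+(\lambda+\lambda')\mu .
\]
The curves on the right are the odd-numbered members of the lifted chain, and $\Psi$ fixes $\mu$. So $\Psi(\hat\delta_j)$ has parity $\lambda+\lambda'$.
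\end{proof}

\begin{proof}[Proof of Proposition \ref{propAbsorb} assuming Lemma \ref{lmLoops}]
We first show that some $\delta_j$ has vanishing lifts of both parities. In case (B), $\delta_0$ is isotopic to $\gamma_1$. So $(0,0)$ and $(0,1)$ lie in $\Lambda$ by parts (1) and (3) of Lemma \ref{lmLoops}.

In case (A), part (3) gives $(g-1,1)\in\Lambda$. The curve $\delta_{k-2}$ is isotopic to $\gamma_{2k-1}$ across an annulus which contains one point over $t=\infty$. At that point the constant section has index $\pm2k$, which is even. So part (1) gives $(k-2,0)\in\Lambda$.

Starting from these two elements, use Lemma \ref{lmSubtract} to subtract the one with smaller first entry from the other, until the first entries agree. The process ends with $(d,\lambda),(d,\lambda')\in\Lambda$. Divide all first entries by $d$. The determinant of the two vectors is then defined modulo $2$, and subtraction does not change it. At the start it is $(k-2)/d$, which is odd. At the end it is $\lambda+\lambda'$. Thus $\lambda\ne\lambda'$.

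In both cases (T2) shows that $G_0$ contains an odd multiple of some $\PD[\delta_j]$. This class is nonzero modulo $2$, since $\delta_j$ meets $\gamma_{2j+2}$ once. The image of $G_0$ in $H^1(C;\Z/2)$ is invariant under all the $T_{\gamma_i}$. Applying $T_{\gamma_{2j+2}}$ shows that it contains $\PD[\gamma_{2j+2}]$. By (T3) it contains every $\PD[\gamma_i]$, and these classes span $H^1(C;\Z/2)$.
\end{proof}

\subsection{Construction of the loops}\label{secLoops}

\begin{proof}[Proof of Lemma \ref{lmLoops}]
Parts (1) and (2) hold for all choices. The choices are made in the proof of part (3).

\medskip\noindent\textit{Step 1: Algebraic loops.}
K\"ahler forms in a fixed class form a convex set. So every loop in $\cU$ gives a loop of pairs. Its monodromy depends only on the homotopy class of the loop of polynomials $a$ with distinct roots.

Exchange $t_i$ and $t_{i+1}$ by a half twist along the arc, keeping the leading coefficient of $a$ fixed. After a small perturbation this loop lies in $\cU$, whose complement has real codimension at least two. The half twist is realized by an isotopy of $\PP^1$ supported in a disk in $\C$. Lift this isotopy to the double covers, and to the normal bundles by keeping $u$ constant. The half twist lifts to $T_{\gamma_i}$, so the monodromy is $\tau_{\gamma_i^\flat}$. This proves (1). The loop $e^{2\pi is}(a,a_1,e)$ has monodromy $w\mapsto-w$, which proves (2).

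\medskip\noindent\textit{Step 2: A toric corner.}
Give $S'$ a toric K\"ahler form $\om_T$ in the class $A$. Let $(h_1,h_2)$ be the moment map for the rotations of $t$ and $x'$. We normalize it so that affine lengths are areas and the point $t=x'=0$ maps to the origin. The moment polygon is
\[
h_1\ge0,\qquad 0\le h_2\le\tfrac12,\qquad h_1+(2k-2\nu)h_2\le n-\nu .
\]
Its top edge is the image of $\Delta$ and has length $n-k\ge4$.

The function $h=h_1-h_2$ generates the circle action $(t,x')\mapsto(e^{i\phi}t,e^{-i\phi}x')$. Let $I=[-\frac14,\frac14]$. The strip $\{h\in I\}$ misses the edge corresponding to $t=\infty$, and its only vertex is the origin. So the invariant function $\zeta=tx'$ is a well defined map $h^{-1}(I)\to\PP^1$. Along each fiber of $\zeta$, the function $h$ parametrizes the circle orbits and takes every value in $I$. Hence
\[
(h,\zeta):h^{-1}(I)\longrightarrow I\times\PP^1
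\]
is the quotient map of the action. It is a principal circle bundle away from $(0,0)$. The weights at the fixed point are $(1,-1)$, so the bundle has Euler number $\pm1$ on a small sphere around $(0,0)$.

Choose a closed disk $\Theta\subset\PP^1$ which contains the ray $[0,\infty]$ in its interior and contains no root of $\zeta^{2g}+1$. Put $V=\{h\in I,\ \zeta\in\Theta\}$. This set is compact. It is simply connected, since the complement of the fixed point in $V$ is homotopy equivalent to $S^3$. It meets $\Delta$ in an annulus $\{\zeta=\infty\}=\{r_1\le|t|\le r_2\}$ with $r_1>0$.

For $(a,a_1,e)=(t^{2g-2\nu},0,1)$, the branch curve of \eqref{eqYprime} over $t\neq\infty$ is $\{(tx')^{2g}+1=0\}$. Its closure misses $V$. Choose a point of $\cU$ close to this triple. Then the branch curve still misses $V$. The polynomial $a$ has $2g-2\nu$ roots with $|t|<r_1$, and its other roots have $|t|>r_2$. We choose the arc and the circles so that $\ell_{g-1-\nu}$ is the circle $\Delta\cap\{h=0\}$.

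The point blown up in case (B) lies on the ramification curve, so $p$ is an unbranched double cover near $V$. Since $V$ is simply connected, we may identify it with one of its two lifts to $Y$. Then $C\cap V$ is an annulus with core $\delta=\delta_{g-1-\nu}$.

\medskip\noindent\textit{Step 3: Moving $C$ around the corner.}
Let $Q=[0,1]\times I$. Since $\Theta$ is a disk, there is a smooth map $f:Q\to\operatorname{int}\Theta$ such that $f=\infty$ near $\partial Q$, and such that the loop $s\mapsto f(s,0)$ avoids $0$ and winds once around it in $\Theta$. Define
\[
C_s=(C\setminus V)\cup\{y\in V:\ \zeta(y)=f(s,h(y))\}.
\]
This is a loop of embedded surfaces which avoid the fixed point. The annulus $C_s\cap V$ is invariant under the circle action, and $dh$ does not vanish on it. Since $h$ is the Hamiltonian of the action, the annulus is symplectic for $p^*\om_T$.

We now perturb $p^*\om_T$ to a K\"ahler form. On $Y'$ the pullback of $\om_T$ is semipositive. Its kernel is a line field along the ramification curve, transverse to that curve. Adding a small multiple of $i\partial\bar\partial\|w'\|^2$ makes it K\"ahler. Pull the result back to $Y$ and add $\rho\vartheta$. Here $\vartheta$ is a closed real $(1,1)$-form dual to $C$, chosen in case (B) to be positive on $E$. For small rational $\rho>0$ we get a K\"ahler form in the class $\kappa_\rho$.

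If both perturbations are small, the compact family of annuli $C_s\cap V$ remains symplectic. The rest of $C_s$ is holomorphic. So $(Y,C_s)$ is a loop of pairs.

\medskip\noindent\textit{Step 4: The monodromy.}
The annuli $C_s\cap V$ form the principal circle bundle over $Q$ pulled back by $(s,h)\mapsto(h,f(s,h))$. Near $\partial Q$ it is trivialized by a fixed trivialization of $C\cap V\to I$. The map sends $\partial Q$ into the segment $I\times\{\infty\}$, so it defines a $2$-sphere in $(I\times\Theta)\setminus\{(0,0)\}$. Its degree about $(0,0)$ is, up to sign, the winding number of $f(\cdot,0)$, as one sees by intersecting with a ray in $\{0\}\times\Theta$.

The relative Euler number of the bundle over $Q$ is therefore $\pm1$. Trivializing the family equivariantly, we find that the monodromy rotates the orbit at level $h$ by an angle which runs from $0$ to $\pm2\pi$. This is $T_\delta^{\pm1}$.

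The normal bundle of $C_s\cap V$ is the pullback of $T\Theta$. A trivialization of $T\Theta$ gives invariant framings of all these bundles, independent of $s$ near $\partial Q$. So the monodromy is $\tau_{\hat\delta}^{\pm1}$, where $\hat\delta\subset M$ is an orbit of the circle action. Along this orbit $t$ winds once, and $u=t^{-2\nu}/x'$ winds $1-2\nu$ times. This number is odd, which proves (3).
\end{proof}

\begin{rmk}
The segment $\{h=0\}$ in the polygon is the eigenline of the node that a nodal trade at the origin would create. Over it lies the Lagrangian disk $\{h=0,\ \zeta\in[0,\infty]\}$, with boundary $\delta$. On the torus $M|_\delta$, the curve $\hat\delta$ is the vanishing cycle of that node.
\end{rmk}

\section{Canonical degenerations from double covers}\label{secModels}

\subsection{The models}
Let $j$ be either $0$ or $j_*=2\lfloor k/2\rfloor$. Let $P\to\PP^1$ be the bundle of lines in $\cO\oplus\cO(-j)\oplus\cO(j-2k)$, with fiber coordinates $y_0,y_1,y_2$. Fix a polynomial $a$ of degree $2k$ with distinct nonzero roots, and factor it as $a=b_1b_2$ with $\deg b_1=j$. Let $e_i$ be a section of $\cO((2g+2)\deg b_i-2k-6\nu)$. Consider the double cover $T\to P$ given by
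\begin{equation}\label{eqT}
z^2=y_0^{2g-1}y_1y_2(y_0+b_1y_1)+t^{6\nu}\bigl(e_1y_1^{2g+2}+e_2y_2^{2g+2}\bigr),
\end{equation}
where $z$ takes values in $\cO_P(g+1)\otimes\cO(-k)$. We cut it by the pencil
\begin{equation}\label{eqPencil}
b_2y_2-b_1y_1=\eps y_0 .
\end{equation}

For $\eps=0$, equation \eqref{eqPencil} defines a copy of $\FF_{2k}$, parametrized by $(y_1,y_2)=(b_2u,b_1u)$ and $x=y_0/u$. On it the right side of \eqref{eqT} is divisible by $u^2$. Setting $w=z/u$ gives the surface \eqref{eqY} with
\[
a_1=a^2,\qquad e=e_1b_2^{2g+2}+e_2b_1^{2g+2}.
\]

For $j=j_*\ge k-1$ both $e_i$ have nonnegative degree, so $e$ moves in a linear system without base points. Choose $e_1,e_2$ generically. By Bertini's theorem the branch curve of \eqref{eqY} is smooth away from $\Delta$ and, in case (B), away from $t=0$. It is smooth along $\Delta$ because $a$ has simple roots. In case (B) its only point over $t=0$ other than $x=0$ is the simple root $x=-a(0)$. Hence $(a,a^2,e)\in\cU$.

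For $j=0$ take $b_1=1$, $b_2=a$, $e_1=0$ and $e_2=e$. The two values of $j$ then give the same pair $(Y,C)$.

\begin{lemma}\label{lmModels}
Let $\rho\in(0,\frac14]$ be rational. For $j=0$ and $j=j_*$ there is a canonical degeneration $\cX^j$ with the following properties.
\begin{enumerate}
\item Its datum is $\cD_L$ for a $2$-torsion line bundle $L$, where $Y$ has K\"ahler class $\kappa_\rho$.
\item Its smooth fiber $X^j$ is the minimal resolution of a double cover of $\FF_{2k-2j}$, branched along a curve in the class
\[
(2g+2)\bigl(\Delta+(k-j)\Gamma\bigr)+2gk\,\Gamma .
\]
This curve is smooth in case \textup{(A)}. In case \textup{(B)} it has exactly one singular point, of type $x^3+t^6=0$, and for $j=0$ this point is not on $\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Along the curve $\Sigma=\{y_1=y_2=z=0\}$ we may set $y_0=1$, and \eqref{eqT} reads $z^2=y_1y_2$ up to terms of higher order. Let $\widetilde T$ be the blow-up of $T$ along $\Sigma$. Its exceptional divisor is the smooth conic bundle
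\[
F=\{z^2=y_1y_2\}\subset\PP\bigl(\cO(-j)\oplus\cO(j-2k)\oplus\cO(-k)\bigr),
\]
so $\widetilde T$ is smooth along $F$. The divisor of $b_2y_2-b_1y_1$ on $\widetilde T$ is $F+\overline Y$. The scheme-theoretic intersection of these two components is
\[
\{(y_1:y_2:z)=(b_2:b_1:w),\ w^2=a\}=C .
\]
It is smooth, so they meet transversely.

Let $\overline\cX\subset\widetilde T\times\bD$ be defined by \eqref{eqPencil}. Near $F$ it is the graph of a function on $\widetilde T$, hence smooth. At the smooth points of the central fiber it is smooth and submersive over $\bD$. In case (A) we put $\cX^j=\overline\cX$.

In case (B) the singular point of $\overline Y$ lies over the point $o$ given by $t=y_0=0$ and $(y_1:y_2)=(b_2(0):b_1(0))$. This point belongs to every member of the pencil. Near it we set $y_2=1$ and solve \eqref{eqPencil} for $y_1$. Then \eqref{eqT} becomes $z^2=U_1y_0^3+U_2t^6$, where $U_1,U_2$ are units in the variables $(t,y_0,\eps)$. Absorbing the units, we see that $\overline\cX$ is locally $\{z^2=x^3+t^6\}\times\bD$. We define $\cX^j$ by taking the minimal resolution of the first factor.

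In both cases, after shrinking $\bD$, the space $\cX^j$ is smooth, its central fiber is $Y\cup F$, and its other fibers are smooth. For $\eps\ne0$ the surface \eqref{eqPencil} misses $\Sigma$. Eliminating $y_0$ identifies it with $\FF_{2k-2j}$, with $\Delta=\{y_2=0\}$. The term $t^{6\nu}e_2y_2^{2g+2}$ gives the class of the branch curve. This proves (2).

Since $j$ is even, the Veronese map identifies $F$ with the bundle of rank one quotients of $W=\cO(j/2)\oplus\cO(k-j/2)$. The bundle $\cO_F(1)(-C)$ has degree $-1$ on the fibers, so $W\cong q_*(\cO_F(1)|_C)$. Thus $\cO_F(1)|_C$ has degree $\deg W+k=2k$. Therefore $(F,C)\cong(F_L,C)$ for $L=\cO_F(1)|_C\otimes H^{-k}\in\Pic^0(C)$. The two normal bundles of $C$ are dual, so \eqref{eqNormal} gives $L^2\cong\cO_C$.

Finally consider the rational class $K_{\cX^j}+\eta[Y]$. It restricts to $\kappa_\rho$ on $Y$, by \eqref{eqKappa}, and to $K_F+(1+\eta)C$ on $F$. Both restrictions are ample. So the class is relatively ample over a smaller disk, where it is represented by a K\"ahler form. On a smooth fiber it restricts to the canonical class. This proves (1).
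\end{proof}

Take $\rho$ as in Proposition \ref{propAbsorb}. Lemma \ref{lmModels} and Proposition \ref{propSummary} give the following.

\begin{prop}\label{propFibers}
In cases \textup{(A)} and \textup{(B)}, the surfaces $X^0$ and $X^{j_*}$ have ample canonical class and are canonically symplectomorphic. \qed
\end{prop}

\subsection{Proof of Theorem \ref{thmDouble}}
\begin{proof}
(4)$\Rightarrow$(1). We are in case (A). The branch curve of $X^0$ has intersection number $-2k$ with $\Delta$, so it contains $\Delta$. Thus $X^0$ is a surface $X^d_{g,k}$. If $k$ is even, then $j_*=k$ and $X^{j_*}$ is a surface $X^c_{g,k}$.

If $k$ is odd, then $X^{j_*}$ is a double cover of $\FF_2$. The branch class is ample, so its $H^1$ vanishes. The branch curve therefore follows the deformation of $\FF_2$ to $\PP^1\times\PP^1$, in which $\Delta+\Gamma$ becomes a ruling. So $X^{j_*}$ deforms to $X^c_{g,k}$. In both cases Proposition \ref{propFibers} gives (1).

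(1)$\Rightarrow$(2) is clear.

(2)$\Rightarrow$(3). Both surfaces have signature $-4g(g+1)k\ne0$, so a diffeomorphism preserves orientation. An orientation preserving diffeomorphism between minimal surfaces of general type preserves the canonical class up to sign \cite{FM}.

(3)$\Rightarrow$(4). The canonical class of $X^c_{g,k}$ is pulled back from the class of bidegree $(g-1,gk-2)$. The pulled back lattice is primitive. To see this, follow \cite[\S2.3]{Au}: degenerate the branch curve to a union of rulings and use simultaneous resolution of the nodes. The ramification curves over one ruling from each family then pair with the two pulled back classes as a dual basis. So the divisibility is $\gcd(g-1,gk-2)=d$.

On $X^d_{g,k}$ the pullback of $\Delta$ is $2R$ for a curve $R$. The canonical class is $2(g-1)R+n\Gamma$, where $\Gamma$ now denotes the fiber and $n=2(g-1)k+(k-2)$. If $(k-2)/d$ is even, this class is divisible by $2d$, and (3) fails.
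\end{proof}

\subsection{Proof of Theorem \ref{thmHorikawa}}
\begin{proof}
We begin with (H2), using case (B). A smooth double cover with the branch class of Lemma \ref{lmModels} has $K^2=8k-8$ and $\chi=4k-1$. Resolving the point $z^2=x^3+t^6$ lowers each number by one. So $X^j$ has $K^2=8k-9$ and $\chi=4k-2$. Then $p_g\ge\chi-1=4k-3$, and Noether's inequality forces equality.

The singularity is simple elliptic. So the canonical forms of $X^j$ correspond to the sections of the adjoint bundle on $\FF_{2k-2j}$ that vanish at $o$. The adjoint bundle has degree one on the fibers. The canonical image is therefore the elementary transform of $\FF_{2k-2j}$ at $o$.

For $j=0$ the point $o$ is not on $\Delta$, and the image is $\FF_{2k-1}$. For $j=j_*$ the image is $\FF_1$ or $\FF_3$, and $3<2k-1$. Thus $X^0$ and $X^{j_*}$ represent the two deformation types in (H2). They are canonically symplectomorphic by Proposition \ref{propFibers}. By Catanese's theorem, the same holds for any two surfaces with these invariants.

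Now let $X$ and $X'$ be homeomorphic surfaces as in the statement. Both have negative signature, so the homeomorphism preserves orientation, and they have the same $K^2$ and $p_g$. If they are deformation equivalent, Catanese's theorem applies. Otherwise they are the two types in (H2), which we have just treated, or the two types in (H1) with $k$ odd. The last case is Theorem \ref{thmDouble} with $g=2$.
\end{proof}

\end{document}
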